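\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sh}{\mathcal{S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Flow angles and loss of smoothness]{A monotonicity formula for flow angles and loss of smoothness in the two-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a monotonicity formula for all classical solutions of the two-dimensional incompressible Euler equations on the torus and in a periodic channel: the angle turned by an infinitesimal material line, integrated against the vorticity, never decreases. For a steady flow its derivative is the total curvature of Gui, Xie and Xu, and their classification by flow angles extends to time-dependent flows. Either the winding of material lines tends to infinity, or the velocity approaches the set of shear flows. In the channel we deduce that every solution whose vorticity has no critical point is either a steady shear flow or has vorticity tending to infinity in $W^{2,1}$. In particular, every smooth small perturbation of Poiseuille flow that is not a shear flow loses smoothness in infinite time. On the torus, the Lagrangian flow map of every nonconstant solution tends to infinity in $W^{1,1}$. The latter result also uses a new inequality, which bounds the winding of an area-preserving isotopy by the $W^{1,1}$ norm of its final map.
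\end{abstract}

\maketitle

\section{Introduction and main results}

We consider the time-dependent Euler system
\begin{equation}\label{Euler}
\partial_t\bv+\bv\cdot\nabla\bv+\nabla P=0,\qquad \Div\bv=0\qquad\text{in }\R\times\Omega,
\end{equation}
where $\Omega$ is the torus $\T^2$ or the channel $\Omega_c=\T\times(-1,1)$, and $\T=\R/2\pi\mathbb Z$. In the channel we impose the slip condition $v_2=0$ on the walls. On the torus we assume $\int\bv=0$, which a Galilean transformation always achieves. The vorticity is $\omega=\partial_1v_2-\partial_2v_1$. By a \emph{solution} we mean the global classical solution with H\"older continuous initial vorticity $\omega_0$; see \cite{MP}.

The simplest solutions are the shear flows, and much is known about when a \emph{steady} solution has to be one of them. Hamel and Nadirashvili \cite{HN} proved this for flows in a strip that stay away from stagnation. Gui, Xie and Xu \cite{GXX} allowed stagnation points and classified steady flows by the set of directions taken by the velocity. In the periodic setting their theorem says that a steady flow which omits a direction is a shear flow. The proof rests on the \emph{total curvature}
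\begin{equation}\label{TC}
\int_\Omega\frac{|\nabla P|^2}{|\bv|^2}\,dx,
\end{equation}
which has since been studied in \cite{GRXX,GLXX,GWXY}. They deduced that all traveling waves near a strictly convex shear flow are shear flows, extending a result of Coti Zelati, Elgindi and Widmayer \cite{CEW} for Poiseuille flow.

Such rigidity theorems matter largely because of what they suggest about the dynamics. If a region of phase space contains no nontrivial steady state, one expects the solutions in it to create small scales. Yudovich \cite{Y} conjectured that this loss of smoothness is typical. The absence of steady states and traveling waves does not, however, exclude periodic, quasi-periodic or more complicated smooth motions.

Rigorous results on the creation of small scales have relied on additional structure. The Lyapunov functions of Yudovich live on the boundary \cite{Y,MSY}. The examples of Nadirashvili \cite{N}, Denisov \cite{Den}, and Kiselev and \v Sver\'ak \cite{KS} use a boundary or a symmetry. Koch \cite{K} studied perturbations of steady states. Drivas, Elgindi and Jeong \cite{DEJ} proved twisting and generic growth near stable steady states. Shnirelman \cite{Sh} and Said \cite{Said} exploited the singularities of data of finite regularity, and Alazard and Said \cite{AS} obtained loss of regularity for a Baire generic set of smooth data. We refer to \cite{DE} for a survey.

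In this paper we show that \eqref{TC} is the steady case of the dissipation rate of a Lyapunov function for \eqref{Euler}. The resulting theorems concern individual solutions. They need no smallness, symmetry, stability or genericity assumption.

\subsection{Main theorems}

Let $X_t$ be the flow map, so that $\partial_tX_t=\bv(t,X_t)$ and $X_0=\mathrm{id}$. Given a measurable, nowhere vanishing vector field $\xi_0$, the \emph{transported field} $\xi$ is defined by
\[
\xi(t,X_t(a))=\nabla X_t(a)\,\xi_0(a).
\]
We write $\tau=\xi/|\xi|$. The \emph{winding} $\theta(t,a)\in\R$ is the angle through which $\nabla X_s(a)\xi_0(a)$ turns counterclockwise as $s$ goes from $0$ to $t$. Set
\[
\W(t)=\int_\Omega\omega_0(a)\,\theta(t,a)\,da,\qquad
\D(t)=\int_\Omega|\tau\cdot\nabla\bv|^2\,dx.
\]
Let $\Sh$ be the set of shear flows in $L^2(\Omega)$. These are horizontal in the channel and may have any admissible direction on the torus. For $\delta>0$ let
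\[
T_\delta(t)=\big|\{s\in[0,t]:\ \dist_{L^2}(\bv(s),\Sh)\ge\delta\}\big|
\]
be the time spent away from $\Sh$. Throughout, $c$ and $C$ are positive constants which may depend on the solution but not on time.

\begin{theorem}\label{thm:mono}
Let $\Omega=\T^2$ or $\Omega=\Omega_c$. For every solution and every transported field,
\begin{equation}\label{mono}
\frac{d}{dt}\int_\Omega\omega_0\,\theta\,da=\int_\Omega|\tau\cdot\nabla\bv|^2\,dx .
\end{equation}
For each $\delta>0$ there is $c_\delta>0$ such that $\W(t)\ge c_\delta T_\delta(t)$ for $t\ge0$. Moreover, exactly one of the following holds as $t\to+\infty$:
\begin{enumerate}
\item[(a)] $\W$ is bounded, and $\dist_{L^2}(\bv(t),\Sh)\to0$;
\item[(b)] $\W(t)\to+\infty$.
\end{enumerate}
The alternative does not depend on $\xi_0$. If $\tau$ omits a direction for all $t\ge0$, then {\rm(a)} holds.
\end{theorem}

\begin{remark}
For a steady flow, $\bv$ is itself transported. On the stagnation set $\nabla\bv=0$ almost everywhere, so any choice of $\xi_0$ there contributes nothing. Elsewhere $\tau\cdot\nabla\bv=-\nabla P/|\bv|$. Thus $\D$ equals the total curvature \eqref{TC}, and the last assertion of Theorem \ref{thm:mono} reduces to the classification of \cite{GXX} in these two domains.
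\end{remark}

The field $\nabla^\perp\omega=(-\partial_2\omega,\partial_1\omega)$ is transported by every solution. This turns \eqref{mono} into information on the vorticity itself.

\begin{theorem}\label{thm:channel}
Let $\Omega=\Omega_c$, and let $\omega_0\in C^2(\overline\Omega)$ have no critical point in $\overline\Omega$. Then either $\bv$ is a steady shear flow, or
\[
\lim_{t\to+\infty}\|\nabla^2\omega(t)\|_{L^1}=\infty
\quad\text{and}\quad
\max_{0\le s\le t}\|\nabla^2\omega(s)\|_{L^1}\ge c\,t^{1/9}\ \text{ for large }t .
\]
\end{theorem}

The hypothesis is open in $C^1$, and the theorem applies to $C^\infty$ and analytic data. In this class of data there are therefore no smooth periodic or quasi-periodic solutions, and no orbits bounded in $C^2$ in vorticity, apart from the shear flows. The condition on critical points cannot be dropped, in view of the steady states and traveling waves of \cite{LZ,CL}.

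The next theorem says that level curves of the vorticity which start as graphs must overturn, or at least degenerate.

\begin{theorem}\label{thm:overturn}
Let $\Omega=\Omega_c$ and $\omega_0\in C^1(\overline\Omega)$. Suppose that $\partial_2\omega>0$ in $[0,\infty)\times\overline\Omega$, and that one of the following holds:
\begin{enumerate}
\item[(i)] $\partial_2\omega$ has a positive lower bound on $[0,\infty)\times\overline\Omega$;
\item[(ii)] $\omega_0$ does not change sign.
\end{enumerate}
Then $\bv$ is a steady shear flow. The same is true with $-\partial_2\omega$ in place of $\partial_2\omega$.
\end{theorem}

On the torus the vorticity always has critical points, and there are many smooth steady states. The Lagrangian motion is nevertheless always irreversible.

\begin{theorem}\label{thm:torus}
Let $\Omega=\T^2$. Every solution with $\omega_0\not\equiv0$ satisfies
\[
\lim_{t\to+\infty}\|\nabla X_t\|_{L^1}=\infty
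\quad\text{and}\quad
\max_{0\le s\le t}\|\nabla X_s\|_{L^1}\ge c\,t^{1/3}\ \text{ for }t\ge0 .
\]
In addition, $\|\nabla X_t\|_{L^1}\ge c_\delta T_\delta(t)$ for all $\delta>0$ and $t\ge0$.
\end{theorem}

\begin{remark}
The last bound gives linear growth for every solution that stays away from $\Sh$. No faster rate holds in general, since smooth steady flows can have exactly linear growth. We do not know whether the exponent $1/3$ can be raised to $1$ for all solutions, and we do not expect the exponent $1/9$ in Theorem \ref{thm:channel} to be optimal. For the iterates of a single nontrivial Hamiltonian diffeomorphism of $\T^2$, linear growth of the differential in $L^\infty$ is known \cite{Pol}. That result uses the group property, which $X_t$ lacks. The rate $t^{1/3}$ also appears in \cite{Said}, for data of finite regularity and a norm of $X_t$ adapted to the datum.
\end{remark}

\begin{remark}
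By Theorem \ref{thm:torus}, the only closed geodesics of the $L^2$ metric on the group of smooth area-preserving diffeomorphisms of the flat torus are generated by translations. In particular, no nonconstant steady flow on $\T^2$ has a time-periodic flow map.
\end{remark}

\subsection{Some consequences}

We first pass from traveling waves near a convex shear flow, treated in \cite{GXX} on the infinite strip, to all solutions in the periodic channel.

\begin{coro}\label{cor:convex}
Let $s\in C^2([-1,1])$ satisfy $\min s''>0$, and put $\omega_{sh}=-s'(x_2)$. Let $\bv$ be a solution in $\Omega_c$ which is not a shear flow, with $\omega_0\in C^2(\overline{\Omega_c})$ and $\|\partial_2(\omega_0-\omega_{sh})\|_{L^\infty}<\min s''$. Then
\[
\sup_{t\ge0}\|\partial_2(\omega(t)-\omega_{sh})\|_{L^\infty}\ge\min s''
\quad\text{and}\quad
\lim_{t\to+\infty}\|\nabla^2\omega(t)\|_{L^1}=\infty .
\]
\end{coro}

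This follows at once from Theorem \ref{thm:overturn} (i) and Theorem \ref{thm:channel}. So near Poiseuille flow, loss of smoothness occurs for all data outside the set of shear flows. In particular it occurs on a relatively open and dense set in $C^\infty$.

Second, Theorem \ref{thm:torus} gives a form of Yudovich's conjecture on the whole phase space of the torus.

\begin{coro}\label{cor:generic}
Let $k\ge1$. For a residual set of mean-zero $\omega_0\in C^k(\T^2)$,
\[
\limsup_{t\to+\infty}\,t^{-\gamma}\|\nabla^k\omega(t)\|_{L^1}=\infty\qquad\text{for every }\gamma<k/3 .
\]
\end{coro}

For $k=1$ this says that the total length of the vorticity contours is generically unbounded. The passage from growth of $\nabla X_t$ to generic growth of the vorticity follows known lines \cite{K,DE}. The new input is that $\nabla X_t$ grows for every nonzero datum.

\subsection{Key ideas of the proofs}

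The rotation rate of a material line obeys the pointwise identity
\[
\omega\,\dot\theta=|\tau\cdot\nabla\bv|^2+\det\nabla\bv .
\]
The determinant integrates to zero, and $\omega$ is constant along trajectories. These two facts give \eqref{mono}. The kinematic equation for $\dot\theta$ is classical, see for instance \cite{LKH}, and the unweighted average of $\theta$ is Ruelle's rotation number \cite{R}. Integrating a Riccati equation along an invariant line field goes back to E.~Hopf \cite{EH}. We are not aware of an earlier use of the weight $\omega$ to obtain a monotone quantity in the interior of the fluid.

A small value of $\D$ forces $\det\nabla\bv$ to be small, and then $\bv$ is close to a shear flow. In the channel, conservation of $\int x_2\omega$ prevents a vorticity without critical points from approaching a shear profile in a strong norm. On the other hand, the winding of its level curves is bounded by their curvature. Theorem \ref{thm:channel} results from comparing these two facts.

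On the torus we must bound the winding, which records the whole history of the flow, by the final map alone. John \cite{J} and Astala, Iwaniec, Prause and Saksman \cite{AIPS} proved estimates of this kind for bi-Lipschitz maps. We show that for area-preserving maps the $W^{1,1}$ norm suffices, with linear dependence (Proposition \ref{pro:rot}). The proof uses the chord angles from H.~Hopf's proof of the Umlaufsatz \cite{HH}, together with a maximal inequality.

Section \ref{sec:pre} collects preliminary facts, and Section \ref{sec:mono} contains the proof of Theorem \ref{thm:mono}. Theorems \ref{thm:channel} and \ref{thm:overturn} are proved in Section \ref{sec:channel}. Section \ref{sec:rot} is devoted to the winding inequality, from which Theorem \ref{thm:torus} and Corollary \ref{cor:generic} are derived in Section \ref{sec:torus}.

\section{Preliminaries}\label{sec:pre}

Matrices carry the Frobenius norm. The map $X_t$ is an area-preserving $C^1$ diffeomorphism, and $\omega(t)\circ X_t=\omega_0$. If $\omega_0\in C^k$, then $\omega(t)\in C^k$ for all $t$. In the sense of distributions,
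\begin{equation}\label{detdiv}
\det\nabla\bv=\partial_2(v_2\partial_1v_1)-\partial_1(v_2\partial_2v_1).
\end{equation}
Since $v_2=0$ on the walls, and $|\nabla\bv|^2=\omega^2-2\det\nabla\bv$, it follows that
\begin{equation}\label{null}
\int_\Omega\det\nabla\bv\,dx=0,\qquad \|\nabla\bv(t)\|_{L^2}=\|\omega_0\|_{L^2}.
\end{equation}
Elliptic estimates and conservation of energy bound $\bv(t)$ in $W^{1,4}$, hence in $L^\infty$, uniformly in time. The field $\partial_t\bv$ is the Leray projection of $-\bv\cdot\nabla\bv$. Therefore
\begin{equation}\label{lip}
\|\bv(t)-\bv(s)\|_{L^2}\le C|t-s| .
\end{equation}

For a unit vector $e$, let $\theta(t,a,e)$ be the winding that corresponds to $\xi_0(a)=e$. Independent vectors remain independent under $\nabla X_t(a)$, and opposite vectors have the same winding. Hence
\begin{equation}\label{twodir}
|\theta(t,a,e)-\theta(t,a,e')|<\pi\qquad\text{for all }e,e' .
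\end{equation}

The following lemma shows that the determinant detects the distance to shear flows.

\begin{lemma}\label{lem:det}
{\rm(i)} In the channel, $\|v_2\|_{L^2}^2\le C\|\det\nabla\bv\|_{L^1}$.

{\rm(ii)} In both domains, for each $\delta>0$ there is $\varepsilon>0$ such that $\dist_{L^2}(\bv(t),\Sh)\ge\delta$ implies $\|\det\nabla\bv(t)\|_{L^1}\ge\varepsilon$.
\end{lemma}

\begin{proof}
(i) Let $q(x_2)=\int_\T v_2^2\,dx_1$. By \eqref{detdiv} and incompressibility, $q''=-2\int_\T\det\nabla\bv\,dx_1$. As $q(\pm1)=0$, the estimate follows.

(ii) Suppose $\|\det\nabla\bv(t_n)\|_{L^1}\to0$. Along a subsequence, $\bv(t_n)\to\mathbf u$ uniformly and weakly in $W^{1,4}$. It suffices to show that $\mathbf u\in\Sh$. In the channel, (i) gives $u_2=0$, and then $\partial_1u_1=0$.

On the torus, \eqref{detdiv} gives $\det\nabla\mathbf u=0$ almost everywhere. We use the following theorem of Pakzad \cite[Proposition 1.1]{Pak}. If $g\in W^{1,2}(B;\R^2)$ on a disc $B$ has almost everywhere symmetric and singular gradient, then $g$ is continuous, and each point of $B$ has a neighborhood on which $g$ is constant or lies on a chord of $B$ on which $g$ is constant.

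Apply this to the periodic extension of $\mathbf u^\perp$ on larger and larger discs. Every point at which $\mathbf u$ is not locally constant then lies on a full line along which $\mathbf u$ is constant. If $\mathbf u$ is not constant, these lines carry more than one value. Lines with different values cannot meet, so all of them are parallel to one vector $e$. On any other line parallel to $e$, the field $\mathbf u$ is locally constant. Thus $\mathbf u$ depends only on $x\cdot e^\perp$. Being divergence free with mean zero, it is parallel to $e$.
\end{proof}

We also need a classical consequence of the conservation of impulse.

\begin{lemma}\label{lem:impulse}
Let $\Omega=\Omega_c$. If $\omega(t_n)\to\bar\omega(x_2)$ in $L^1$ for some times $t_n$ and some monotone function $\bar\omega$, then $\bv$ is a steady shear flow.
\end{lemma}

\begin{proof}
Integration by parts gives
\[
\frac{d}{dt}\int x_2\omega=\int v_2\omega=\int v_1\partial_2v_2=-\int v_1\partial_1v_1=0 .
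\]
So $\omega_0$ and $\bar\omega$ have the same distribution function, and $\int x_2\omega_0=\int x_2\bar\omega$. Assume that $\bar\omega$ is nondecreasing; the other case is symmetric. Among sets of given area, the strip adjacent to the upper wall is the only maximizer of $\int x_2\,dx$. By the layer cake formula, almost every superlevel set of $\omega_0$ must be this strip. Hence $\omega_0=\bar\omega$, and the initial velocity is a shear flow.
\end{proof}

\section{The monotonicity formula}\label{sec:mono}

\begin{proof}[Proof of Theorem \ref{thm:mono}]
Along a trajectory $\dot\xi=(\nabla\bv)\xi$. In the positively oriented orthonormal frame $(\tau,\tau^\perp)$, the trace-free matrix $\nabla\bv$ has the form
\[
\begin{pmatrix}p&r\\ q&-p\end{pmatrix}.
\]
Here $\dot\theta=q$, $\omega=q-r$ and $|\tau\cdot\nabla\bv|^2=p^2+q^2$. Since $\det\nabla\bv=-p^2-qr$, we obtain
\begin{equation}\label{pointwise}
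\omega\,\dot\theta=q^2-qr=|\tau\cdot\nabla\bv|^2+\det\nabla\bv .
\end{equation}
The function $\dot\theta$ is continuous in $t$ and bounded on bounded time intervals, so $\W'=\int\omega_0\dot\theta\,da$. We use $\omega_0=\omega\circ X_t$, change variables, and insert \eqref{pointwise} and \eqref{null}. This proves \eqref{mono}.

Next, $|\det\nabla\bv|\le|\tau\cdot\nabla\bv|\,|\tau^\perp\cdot\nabla\bv|$. The Cauchy--Schwarz inequality and \eqref{null} give
\begin{equation}\label{detD}
\|\det\nabla\bv(t)\|_{L^1}^2\le\|\omega_0\|_{L^2}^2\,\D(t).
\end{equation}
By Lemma \ref{lem:det} (ii), $\D(t)\ge c_\delta$ whenever $\dist_{L^2}(\bv(t),\Sh)\ge\delta$. Therefore $\W(t)\ge c_\delta T_\delta(t)$.

Since $\W$ is nondecreasing, it is either bounded or tends to $+\infty$. If it is bounded, then $T_\delta$ is bounded for every $\delta$. By \eqref{lip}, the distance from $\bv(t)$ to $\Sh$ is a Lipschitz function of $t$, so it tends to zero.

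By \eqref{twodir}, a change of $\xi_0$ changes $\W$ by at most $\pi\|\omega_0\|_{L^1}$. Finally, if $\tau$ omits a direction, then $|\theta|<2\pi$ and $\W$ is bounded.
\end{proof}

\begin{remark}
Suppose that $\omega_0\in C^1(\overline{\Omega_c})$ has no critical point and is constant on each wall. Let $\alpha[\omega]$ be the continuous angle of inclination of the level curves of $\omega$ that vanishes on the lower wall. Taking $\xi=\nabla^\perp\omega$, we see that
\[
\omega\mapsto\int_{\Omega_c}\omega\,\alpha[\omega]\,dx
\]
differs from $\W$ by a constant along the solution. It is thus a Lyapunov function which depends on the vorticity alone. By \eqref{detD} and Lemma \ref{lem:det} (i), it is strictly increasing except on shear flows.
\end{remark}

\section{Flows in a channel}\label{sec:channel}

In this section $\Omega=\Omega_c$, the initial vorticity has no critical point in $\overline\Omega$, and $\xi_0=\nabla^\perp\omega_0$. Since $\det\nabla X_t=1$, the transported field is $\xi=\nabla^\perp\omega$. In particular, $\omega(t)$ has no critical point at any time.

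We first bound the winding by the curvature of the level curves.

\begin{lemma}\label{lem:curv}
If $\omega_0\in C^2(\overline\Omega)$, then $\|\theta(t)\|_{L^1}\le C(1+\|\nabla^2\omega(t)\|_{L^1})$.
\end{lemma}

\begin{proof}
Let $K_t(w)$ be the integral of the absolute curvature $|\kappa|$ over the level set $\{\omega(t)=w\}$. Since $|\kappa|\,|\nabla\omega|\le|\nabla^2\omega|$, the coarea formula yields
\begin{equation}\label{Kt}
\int K_t(w)\,dw\le\|\nabla^2\omega(t)\|_{L^1}.
\end{equation}
For almost every $w$, the set $\{\omega_0=w\}$ consists of finitely many arcs with endpoints on the walls and finitely many closed curves. We claim that on this set
\begin{equation}\label{levelbound}
|\theta(t,\cdot)|\le2\pi+K_0(w)+K_t(w).
\end{equation}

Consider first an arc. On a wall the horizontal direction is invariant, so \eqref{twodir} gives $|\theta|<\pi$ at an endpoint. Along the arc, $\theta$ is the difference between the tangent angles of the image and of the arc itself. It therefore varies by at most $K_0(w)+K_t(w)$.

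Consider next a closed curve. It is not contractible, for otherwise it would enclose a critical point. Hence it lifts to a simple curve $\gamma$ with $\gamma(\lambda+1)=\gamma(\lambda)+(2\pi,0)$. Let $\gamma_t$ be its image under the lifted flow. For $\lambda<\lambda'$, let $\vartheta_t(\lambda,\lambda')$ be the argument of $\gamma_t(\lambda')-\gamma_t(\lambda)$. We choose it continuous in all variables, with $\vartheta_t(\lambda,\lambda+1)=0$. It extends continuously to $\lambda=\lambda'$ as a tangent angle, and
\[
\theta(t,\gamma(\lambda))=\vartheta_t(\lambda,\lambda)-\vartheta_0(\lambda,\lambda).
\]
Let $\gamma_t(\lambda_*)$ be a highest point of $\gamma_t$. All chords issuing from it point into the closed lower half-plane, so $|\vartheta_t(\lambda_*,\lambda_*)|\le\pi$. Consequently $|\vartheta_t(\lambda,\lambda)|\le\pi+K_t(w)$ for all $\lambda$. The same bound holds at time $0$, and \eqref{levelbound} follows.

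Because $\nabla\omega_0\ne0$ on $\overline\Omega$, the integral of $|\nabla\omega_0|^{-1}$ over $\{\omega_0=w\}$ is bounded uniformly in $w$. The lemma now follows from the coarea formula for $\omega_0$, \eqref{levelbound} and \eqref{Kt}.
\end{proof}

The next lemma says that the horizontal variation of the vorticity cannot disappear.

\begin{lemma}\label{lem:osc}
If $\bv$ is not a steady shear flow, then $\inf_t\|\partial_1\omega(t)\|_{L^1}>0$.
\end{lemma}

\begin{proof}
Suppose $\|\partial_1\omega(t_n)\|_{L^1}\to0$. Let $M_n(y)$ and $m_n(y)$ be the maximum and minimum of $\omega(t_n)$ on the circle $\{x_2=y\}$. Then $\int_{-1}^1(M_n-m_n)\,dy\to0$. Since $\omega(t_n)$ has no interior extremum, for $y_1<y_2<y_3$ we have
\begin{equation}\label{quasi}
\begin{aligned}
M_n(y_2)&\le\max\{M_n(y_1),M_n(y_3)\},\\
m_n(y_2)&\ge\min\{m_n(y_1),m_n(y_3)\}.
\end{aligned}
\end{equation}
Thus $M_n$ and $m_n$ each have at most two intervals of monotonicity. They are also uniformly bounded. By Helly's theorem, along a subsequence they converge to a common limit $\bar\omega$ on a set of full measure.

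On this set, \eqref{quasi} shows that $\bar\omega(y_2)$ always lies between $\bar\omega(y_1)$ and $\bar\omega(y_3)$. So $\bar\omega$ is monotone. Moreover $\omega(t_n)\to\bar\omega(x_2)$ in $L^1$, and Lemma \ref{lem:impulse} gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:channel}]
Assume that $\bv$ is not a steady shear flow, and put $N(t)=1+\|\nabla^2\omega(t)\|_{L^1}$. As $\omega$ is bounded, $\|\omega(t)\|_{W^{2,1}}\le CN(t)$.

{\bf Step 1.} We show that
\begin{equation}\label{v2low}
\|v_2(t)\|_{L^2}\ge c\,N(t)^{-2}.
\end{equation}
Let $0<h<1/2$, and let $\rho_h$ be a mollifier supported in the disc of radius $h$. By the trace inequality, the integral of $|\partial_1\omega|$ over $\{|x_2|>1-h\}$ is at most $ChN$. On $\{|x_2|<1-h\}$ we use $\partial_1\omega=\Delta v_2$ to write
\[
\partial_1\omega=(\partial_1\omega-\rho_h*\partial_1\omega)+(\Delta\rho_h)*v_2 .
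\]
Together with Lemma \ref{lem:osc}, this gives
\[
c\le\|\partial_1\omega\|_{L^1}\le ChN+Ch^{-2}\|v_2\|_{L^2}.
\]
Taking for $h$ a small multiple of $1/N$ proves \eqref{v2low}.

{\bf Step 2.} Lemma \ref{lem:det} (i) and \eqref{detD} give $\|v_2\|_{L^2}^4\le C\D$. By \eqref{mono} and Lemma \ref{lem:curv},
\begin{equation}\label{chain}
\int_0^t\|v_2(s)\|_{L^2}^4\,ds\le C\,\W(t)\le C\,N(t).
\end{equation}
With \eqref{v2low} we obtain $\int_0^tN^{-8}\,ds\le CN(t)$. Hence $\max_{[0,t]}N\ge c\,t^{1/9}$.

Suppose finally that $N(t_n)$ is bounded for some $t_n\to\infty$. Then \eqref{chain} implies $\int_0^\infty\|v_2\|_{L^2}^4\,ds<\infty$. In view of \eqref{lip}, $\|v_2(t)\|_{L^2}\to0$. This contradicts \eqref{v2low} at the times $t_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:overturn}]
We treat the case $\partial_2\omega>0$, the other being identical. The field $\nabla^\perp\omega$ stays in a half-plane, so $\W$ is bounded and $\D$ is integrable on $[0,\infty)$. Choose $t_n$ with $\D(t_n)\to0$, and write $\bv^n,\omega^n$ for the velocity and vorticity at time $t_n$. By \eqref{detD}, $\det\nabla\bv^n\to0$ in $L^1$. By Lemma \ref{lem:det} (i), along a subsequence $\bv^n$ converges weakly in $W^{1,4}$ to a shear flow. Its vorticity $\bar\omega(x_2)$ is the weak limit of $\omega^n$ and is nondecreasing. By Lemma \ref{lem:impulse}, it suffices to prove that $\omega^n\to\bar\omega$ in $L^1$.

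Since $\partial_2\omega^n$ has one sign, $\|\partial_2\omega^n\|_{L^1}\le4\pi\|\omega_0\|_{L^\infty}$. Thus $\Delta v_1^n=-\partial_2\omega^n$ is bounded in $L^1$, and $\nabla v_1^n$ is precompact in $L^1_{loc}$. It is also bounded in $L^4$, so
\[
\partial_1v_1^n\to0,\qquad\partial_2v_1^n\to-\bar\omega\qquad\text{in }L^2(\Omega).
\]
Now
\[
\det\nabla\bv^n=-(\partial_1v_1^n)^2-\partial_2v_1^n\,\partial_1v_2^n,
\qquad
\partial_1v_2^n=\omega^n+\partial_2v_1^n .
\]
It follows that $\bar\omega\,(\omega^n-\bar\omega)\to0$ in $L^1$. As $\omega^n$ is bounded, $\omega^n\to\bar\omega$ in $L^1(\{\bar\omega\ne0\})$.

In case (i), $\bar\omega$ is strictly increasing, so $\{\bar\omega=0\}$ is a null set. In case (ii), $\omega^n$ has one sign and tends weakly to zero on $\{\bar\omega=0\}$, so it tends to zero in $L^1$ there. This completes the proof.
\end{proof}

\section{Winding and deformation}\label{sec:rot}

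The result of this section is purely kinematic.

\begin{pro}\label{pro:rot}
Let $(X_s)_{0\le s\le t}$ be a path of area-preserving diffeomorphisms of $\T^2$, continuous in $C^1$, with $X_0=\mathrm{id}$. Then for every unit vector $e_0$,
\[
\int_{\T^2}|\theta(t,a,e_0)|\,da\le C_0\int_{\T^2}|\nabla X_t|\,da,
\]
where $C_0$ is an absolute constant.
\end{pro}

\begin{proof}
Lift the path to $\R^2$, starting from the identity, and write $X=X_t$ and $\theta(a,e)=\theta(t,a,e)$. For $a\ne b$, let $\Theta(a,b)$ be the angle turned by $X_s(b)-X_s(a)$ as $s$ goes from $0$ to $t$. This function is symmetric, and it is a continuous branch of
\[
\arg(X(b)-X(a))-\arg(b-a).
\]
It tends to $\theta(a,e)$ when both points tend to $a$ along the line through $a$ with direction $e$. Since $X_s-\mathrm{id}$ is uniformly bounded, $\Theta(a,b)\to0$ as $|a-b|\to\infty$.

For $d>0$, let $r(a,e,d)$ be the smallest $r>0$ with $|X(a+re)-X(a)|=d$, and set
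\[
\Phi(a,e,d)=\Theta\big(a,a+r(a,e,d)e\big).
\]
The proof is divided into four steps.

{\bf Step 1.} \emph{If $j$ lies strictly between $0$ and $\theta(a,e_0)$, there is $d>0$ such that}
\begin{equation}\label{level}
|\Phi(a,e,d)-j|\le12\pi\qquad\text{for all }e .
\end{equation}
Fix $d$, and call $b$ admissible if $X$ maps the segment $[a,b]$ into the closed disc of center $X(a)$ and radius $d$, with $X(b)$ on its boundary. Let $b,b'$ be admissible points on different rays from $a$. As $z$ moves along the segment from $a$ to $b'$, the vector $X(z)-X(b)$ stays in a half-plane, and $z-b$ turns by less than $\pi$. Hence $|\Theta(a,b)-\Theta(b',b)|\le2\pi$. Exchanging $b$ and $b'$, we get
\begin{equation}\label{fourpi}
|\Theta(a,b)-\Theta(a,b')|\le4\pi .
\end{equation}
For admissible points on the same ray, comparison with a second ray gives the bound $8\pi$.

The function $d\mapsto r(a,e_0,d)$ is increasing and left-continuous, and its right limit at $d$ also defines an admissible point. So $\Phi(a,e_0,\cdot)$ is left-continuous, with jumps of size at most $8\pi$. It tends to $\theta(a,e_0)$ as $d\to0$ and to $0$ as $d\to\infty$. Therefore $|\Phi(a,e_0,d)-j|\le8\pi$ for some $d$, and \eqref{fourpi} gives \eqref{level}.

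{\bf Step 2.} \emph{For every $a$ and $d$, at least three quarters of the directions $e$ satisfy $r(a,e,d)\le2d$.}

The star-shaped set $\{a+\lambda e:\ 0\le\lambda<r(a,e,d),\ e\in S^1\}$ is mapped into a disc of radius $d$. Since $X$ preserves area,
\[
\frac12\int_{S^1}r(a,e,d)^2\,de\le\pi d^2 .
\]
The claim follows from Chebyshev's inequality.

{\bf Step 3.} \emph{With $r=r(a,e,d)$ and $\Phi=\Phi(a,e,d)$,}
\begin{equation}\label{meanvalue}
\int_0^r|\nabla X(a+\lambda e)|\,\mathbf 1_{\{|\theta(a+\lambda e,e)-\Phi|\le\pi\}}\,d\lambda\ge d .
\end{equation}
Let $n=(X(a+re)-X(a))/d$ and $h(\lambda)=n\cdot(X(a+\lambda e)-X(a))$. On $[0,r]$ the function $h$ attains its maximum $d$ at $r$. Let $\lambda_0$ be a minimum point, so that $h(\lambda_0)\le0$. For $y\in(0,d)$, let $\lambda_y$ be the first point after $\lambda_0$ at which $h=y$. Move a pair of parameters $(\lambda,\lambda')$, one entry at a time, along
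\[
(0,r)\to(\lambda_0,r)\to(\lambda_0,\lambda_y)\to(\lambda_y,\lambda_y).
\]
At each stage $h(\lambda')\ge h(\lambda)$. Thus the chord $X(a+\lambda'e)-X(a+\lambda e)$ starts in the direction $n$ and stays in the half-plane $\{\zeta:\zeta\cdot n\ge0\}$. The chord before the map keeps the direction $e$. Consequently
\[
|\theta(a+\lambda_ye,e)-\Phi|\le\pi/2 .
\]
So the image under $h$ of the set appearing in \eqref{meanvalue} contains $(0,d)$. Since $|h'|\le|\nabla X|$, this proves \eqref{meanvalue}.

{\bf Step 4.} For $j\in\R$ and $e\in S^1$ define on $\T^2$
\[
g_{j,e}=|\nabla X|\,\mathbf 1_{\{|\theta(\cdot,e)-j|\le13\pi\}},\qquad
g^*_{j,e}(a)=\sup_{r>0}\frac1r\int_0^rg_{j,e}(a+\lambda e)\,d\lambda .
\]
The maximal ergodic inequality for the flow $a\mapsto a+\lambda e$ gives
\[
|\{g^*_{j,e}>1/3\}|\le3\int_{\T^2}g_{j,e}\,da .
\]
Let $E_j$ be the set of $a\in\T^2$ for which $j$ lies strictly between $0$ and $\theta(a,e_0)$. By Steps 1--3, each $a\in E_j$ satisfies $g^*_{j,e}(a)\ge1/2$ for at least three quarters of the directions. By Fubini's theorem,
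\[
\frac34|E_j|\le\frac3{2\pi}\int_{S^1}\int_{\T^2}g_{j,e}\,da\,de .
\]
We integrate in $j$. Since $\int|E_j|\,dj=\int|\theta(a,e_0)|\,da$ and $\int g_{j,e}\,dj=26\pi|\nabla X|$, the proposition follows with $C_0=104\pi$.
\end{proof}

\section{Flows on the torus}\label{sec:torus}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Put $G(t)=\|\nabla X_t\|_{L^1}$. For a constant field $\xi_0=e$, denote the corresponding functional by $\W_e$. Proposition \ref{pro:rot} gives
\begin{equation}\label{WG}
\W_e(t)\le C_0\|\omega_0\|_{L^\infty}G(t).
\end{equation}
Together with Theorem \ref{thm:mono}, this proves $G(t)\ge c_\delta T_\delta(t)$.

To get a bound which persists near shear flows, we average over $e$. Let $F$ be a matrix of determinant one with singular values $\sigma\ge1$ and $1/\sigma$, and let $\tau_e=Fe/|Fe|$. A direct integration shows that the mean of $\tau_e\otimes\tau_e$ over $e\in S^1$ has eigenvalues $\sigma^2/(1+\sigma^2)$ and $1/(1+\sigma^2)$. Hence, for any matrix $B$,
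\[
\frac1{2\pi}\int_{S^1}|B\tau_e|^2\,de\ge\frac{|B|^2}{1+\sigma^2}.
\]
Apply this with $F=\nabla X_t(a)$ and $B=\nabla\bv(t,X_t(a))$, for which $|B|^2\ge\omega_0(a)^2/2$. Writing $\sigma(t,a)$ for the larger singular value of $\nabla X_t(a)$, we deduce from \eqref{mono} and \eqref{WG} that
\begin{equation}\label{master}
\int_0^t\int_{\T^2}\frac{\omega_0(a)^2}{\sigma(s,a)^2}\,da\,ds\le4C_0\|\omega_0\|_{L^\infty}G(t).
\end{equation}
By H\"older's inequality,
\[
\Big(\int|\omega_0|^{2/3}\Big)^3\le\int\frac{\omega_0^2}{\sigma^2}\,\Big(\int\sigma\Big)^2 .
\]
Since $\int\sigma\le G$, we obtain $\int_0^tG^{-2}\,ds\le CG(t)$. Therefore $\max_{[0,t]}G\ge c\,t^{1/3}$.

It remains to show that $G(t)\to\infty$. Suppose that $G(t_n)\le C$, where $t_{n+1}\ge t_n+1$. By \eqref{master}, the function $\omega_0^2\sigma^{-2}$ is then integrable over $[0,\infty)\times\T^2$. Along trajectories $|\partial_t\log\sigma|\le|\nabla\bv|$. In view of \eqref{null}, there is a constant $K$ such that
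\[
\int_{\T^2}\log\sigma(s,a)\,da\le K\qquad\text{for all }s\in[t_n,t_n+1]\text{ and all }n .
\]
Let $E=\{|\omega_0|>\frac12\|\omega_0\|_{L^\infty}\}$, a set of positive measure. As $\log\sigma\ge0$, Jensen's inequality gives $\int_E\sigma^{-2}\,da\ge|E|e^{-2K/|E|}$ at all these times. This contradicts the integrability, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
Fix $0<\gamma<k/3$ and $m\in\mathbb N$. Let $Y_m$ be the set of mean-zero $\omega_0\in C^k(\T^2)$ such that
\[
\|\nabla^k\omega(t)\|_{L^1}\le m(1+t)^\gamma\qquad\text{for all }t\ge0 .
\]
We use the following standard stability property. If a sequence of data is bounded in $C^k$ and converges uniformly, then for each fixed $t$ the flow maps and their inverses are bounded in $C^{k,1/2}$ and converge uniformly. They therefore converge in $C^k$. In particular, $Y_m$ is closed.

Suppose that $Y_m$ has an interior point $\omega_0$, which we may take to be nonzero. For some $\varepsilon>0$, the data
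\[
\omega_0^n(a)=\omega_0(a)+\varepsilon n^{-k}\sin(na_i),\qquad n\ge1,\quad i=1,2,
\]
all belong to $Y_m$. Fix $t$ and $i$, and let $A^n$ and $A$ be the inverse flow maps at time $t$ for $\omega_0^n$ and $\omega_0$. Since $\omega^n(t)=\omega_0^n\circ A^n$ and $A^n\to A$ in $C^k$, the chain rule gives
\[
\nabla^k\omega^n(t)=\nabla^k\omega(t)+\varepsilon\sin^{(k)}(nA_i^n)\,(\nabla A_i)^{\otimes k}+o(1)
\]
uniformly as $n\to\infty$. Take $L^1$ norms and change variables by $a=A^n(x)$. The factor $|\sin^{(k)}(na_i)|$ converges weakly to $2/\pi$, so
\[
\frac{2\varepsilon}{\pi}\int_{\T^2}|\nabla A_i|^k\,dx\le2m(1+t)^\gamma .
\]
For an area-preserving map of a surface with a flat frame, $|\nabla A|\circ X_t=|\nabla X_t|$. It follows that $\|\nabla X_t\|_{L^1}\le C(1+t)^{\gamma/k}$ for all $t\ge0$, contrary to Theorem \ref{thm:torus}.

Thus each $Y_m$ is closed and nowhere dense. The corollary follows from Baire's theorem, applied to all $m$ and to a sequence of exponents $\gamma$ increasing to $k/3$.
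\end{proof}

\end{document}
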